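\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{Im}

\title{Abelian varieties of large dimension\\ with maximal Frobenius Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

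\begin{document}
\maketitle

\begin{abstract}
Let $q$ be a prime power. We study the Galois group of the Frobenius polynomial of a $g$-dimensional abelian variety over $\FF_q$, as its isogeny class varies and $g$ grows.

We prove that this group is the full hyperoctahedral group for all but a proportion $q^{-g/2+O(g/\log g)}$ of the isogeny classes. The estimate is uniform in $q$, and the exponent $g/2$ is best possible. Earlier density theorems require $q$ to be large in terms of $g$.

It follows that over any fixed finite field, almost every isogeny class of large dimension is absolutely simple and has maximal angle rank. We also show that almost every class contains a principally polarised variety.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $q$ be a power of a prime $p$ and $A$ an abelian variety of dimension $g$ over $\FF_q$. This paper concerns the Galois group of the characteristic polynomial of Frobenius
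\[ f_A(T)=\prod_{i=1}^g (T-\alpha_i)(T-\bar\alpha_i)\in\ZZ[T],\qquad \alpha_i\bar\alpha_i=q. \]
When $f_A$ is separable, this group permutes the pairs $\{\alpha_i,\bar\alpha_i\}$, so it lies in the hyperoctahedral group $W_g=\{\pm1\}^g\rtimes S_g$. We call the isogeny class of $A$ \emph{generic} if $f_A$ is separable with Galois group $W_g$. Our aim is to determine how rare the non-generic classes are, with no assumption on the size of $q$. Over $\FF_2$, for example, we find that their proportion is $2^{-g/2+o(g)}$.

Much is known when $g$ is fixed and $q$ grows. In that limit DiPippo and Howe \cite{DH} counted the isogeny classes, and Howe and Zhu \cite{HZ} showed that almost all are absolutely simple. Chavdarov \cite{Cha} proved that almost all members of a family of curves with large monodromy have generic jacobian. Kowalski made this quantitative \cite{KowA} and proved a version for isogeny classes \cite{KowB}. None of these density statements applies when $q$ is fixed and $g$ grows. For small $q$ and $g$ there are extensive tables \cite{DKRV}.

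For fixed $q$, the bounds of \cite{DH} and of Lipnowski and Tsimerman \cite{LT} determine the number of isogeny classes only up to a factor $\exp(O(g\log g))$. This is too coarse even to exclude that most classes have an elliptic factor. We know of no earlier proof, for any single $q$, that the proportion of generic classes tends to $1$ with $g$.

The corresponding question for polynomials with coefficients in a box is van der Waerden's problem. In fixed degree it was solved by Bhargava \cite{Bha}. Reciprocal and twisted reciprocal polynomials of fixed degree are treated in \cite{ABO,AO,OD}. In growing degree there are results for independent random coefficients \cite{BV,BKK,BBK,HK}. The coefficients of Weil polynomials, however, are far from independent. They range over a non-convex region, whose width varies from about $\sqrt q$ to about $q^{g/2}$ according to the direction.

Our main result is the following.

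\begin{theorem}[$\subseteq$ Theorems \ref{thm_main} and \ref{thm_consequences}]
For every prime power $q$ and every $g\geq 2$, the proportion of isogeny classes of $g$-dimensional abelian varieties over $\FF_q$ which are not generic is
\[ q^{-g/2+O(g/\log g)}, \]
with an absolute implied constant.

Outside a proportion of at most this size, an isogeny class is absolutely simple, has angle rank $g$, and contains a principally polarised variety.
\end{theorem}

The first assertion is both an upper and a lower bound. Note that each isogeny class is counted once. The theorem says nothing about the much thinner set of jacobians, nor about counts weighted by the number of principal polarisations, for which see \cite{LT}.

Section \ref{sec_weil} sets up coordinates on the space of Weil polynomials. Section \ref{sec_groups} reduces genericity to four conditions. The main one is that some inertia group be generated by a transposition.

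In Section \ref{sec_count} we count isogeny classes up to a factor $q^{O(g/\log g)}$, and show that thickening the region slightly does not change this count. We use a classical operator studied by de Bruijn \cite{dB}. We also round real polynomials to integer ones using polynomials obtained by deleting roots, an idea which appears in Smith's work \cite{Smi}.

Section \ref{sec_small} disposes of the intransitive and imprimitive cases by direct counting.

Section \ref{sec_ram} produces the transposition. The strategy is Bhargava's \cite{Bha}: sieve out primes where a polynomial has index at least two, use a double discriminant for the large primes, and count number fields of small discriminant. Here it has to be carried out uniformly in the degree, and for the last step we use a theorem of Couveignes \cite{Cou}.

The main theorems are deduced in Section \ref{sec_main}.

\section{Weil polynomials}
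\label{sec_weil}

All implied constants are absolute, and we assume that $g$ exceeds a suitable absolute constant. We write $X\lessapprox Y$ for $X\leq q^{O(g/\log g)}Y$, and put $H=q^{g/2}$.

Let $\cT_g\cong\RR^g$ be the affine space of trigonometric polynomials
\[ F(\theta)=2\cos g\theta+\sum_{j=1}^{g-1}2c_j\cos(g-j)\theta+c_g=\prod_{i=1}^g(2\cos\theta-x_i), \]
with real coordinates $c_1,\ldots,c_g$. Let $\cQ$ be the vector space of differences of its elements. With $w=e^{i\theta}$ we have
\begin{equation}\label{eq_series}
w^gF=1+c_1w+\cdots+c_gw^g+c_{g-1}w^{g+1}+\cdots+w^{2g}.
\end{equation}
The $c_j$ and the coefficients of $\prod(x-x_i)$ are related by a triangular substitution with unit diagonal, so they define the same Lebesgue measure.

Let $\Omega_g\subset\cT_g$ be the set where every $x_i$ lies in $[-2,2]$, that is, where all zeros of $F$ are real. On $\Omega_g$ we have $|c_j|\leq\binom{2g}{j}\leq(2g)^j$. DiPippo and Howe \cite{DH} computed its volume to be
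\[ v_g=\frac{2^g}{g!}\prod_{j=1}^g\Bigl(\frac{2j}{2j-1}\Bigr)^{g+1-j}. \]
We only need the consequences
\begin{equation}\label{eq_volume}
1/g\leq v_g/v_{g-1}\leq4,\qquad v_g\geq g^{-g}.
\end{equation}

Let $\Lambda\subset\cT_g$ be the lattice on which every $a_j=q^{j/2}c_j$ is an integer. To $F\in\Lambda$ we attach polynomials $h$ and $f$ by
\[ h(2\sqrt q\cos\theta)=q^{g/2}F(\theta),\qquad f(T)=T^gh(T+q/T)=T^{2g}+a_1T^{2g-1}+\cdots+q^g. \]
This identifies $\Lambda$ with the set of monic $h\in\ZZ[x]$ of degree $g$. Changing the last $m$ of the $a_j$ adds to $h$ an integer polynomial of degree less than $m$, and this correspondence is a $\ZZ$-linear bijection. In particular, increasing $a_g$ or $a_{g-1}$ by one adds $1$ or $x$ to $h$, respectively.

Put $\cP_g=\Omega_g\cap\Lambda$. By the theorems of Weil, Tate and Honda, $A\mapsto f_A$ identifies the set $\cI_g$ of isogeny classes with a subset of $\cP_g$, and this subset contains every element with $p\nmid a_g$. See \cite{Tate,DH}.

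The expected size of $\cP_g$ is
\[ V_g=v_g\,q^{g(g+1)/4}. \]

\begin{definition}
A subset of $\cP_g$ is \emph{negligible} if its cardinality is $\lessapprox V_g/H$.
\end{definition}

By \eqref{eq_volume}, any set with at most $q^{g^2/5}$ elements is negligible.

For crude counts we use power sums, as in \cite{LT}. Coefficients of monic polynomials are numbered from the top, omitting the leading one.

\begin{lemma}\label{lem_interval}
Let $r\geq1$ and let $I$ be an interval of length $4\gamma$. Consider monic polynomials of degree $r$ with all roots in $I$. Once the first $j-1$ coefficients are given, the $j$-th lies in an interval of length $4r\gamma^j/j$.

If $\gamma\geq1$, then at most $(5r)^r\gamma^{r(r+1)/2}$ of these polynomials have integer coefficients.
\end{lemma}

\begin{proof}
After translating and scaling we may take $I=[-2,2]$ and use the coordinates $c_j$. The $2r$ roots of the polynomial \eqref{eq_series} lie on the unit circle, so their $j$-th power sum $s_j$ lies in $[-2r,2r]$. By Newton's identities, $jc_j+s_j$ is determined by $c_1,\ldots,c_{j-1}$. This proves the first claim. The second follows since $4r\gamma^j/j+1\leq5r\gamma^j$.
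\end{proof}

\section{Group Theory}
\label{sec_groups}

The group $W_g$ acts on $g$ pairs of letters. It has two evident quadratic characters: the product $\chi$ of the $g$ signs, and the sign $\operatorname{sgn}$ of the image in $S_g$. The following lemma is standard; compare \cite{ABO}.

\begin{lemma}\label{lem_group}
Let $G\leq W_g$ surject onto $S_g$, and suppose $\chi|_G$ is neither trivial nor equal to $\operatorname{sgn}|_G$. Then either $G=W_g$, or $G=\{\pm1\}\times G_0$ where $G_0$ has an orbit consisting of one letter from each pair.
\end{lemma}

\begin{proof}
Let $M=G\cap\{\pm1\}^g$. This group is stable under $S_g$. As $\chi|_G$ does not factor through $S_g$, it is non-trivial on $M$.

Suppose $M$ contains a non-constant vector. Multiplying it by its image under a suitable transposition gives a vector with exactly two entries $-1$. Thus $M$ contains all vectors with $\chi=1$. Hence $M=\{\pm1\}^g$ and $G=W_g$.

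Otherwise $M=\{\pm1\}$, and $G=\{\pm1\}\times G_0$ with $G_0=\ker\chi|_G\cong S_g$. The stabiliser $S_{g-1}$ of a pair acts on that pair trivially or through its sign character. In the second case, replace $G_0$ by $\{\operatorname{sgn}(\sigma)\sigma:\sigma\in G_0\}$. The action is then trivial, and the orbit of either letter of the pair is as required.
\end{proof}

For $h\in\Lambda$ put
\[ N(h)=h(2\sqrt q)\,h(-2\sqrt q)\in\ZZ. \]
If $h\in\cP_g$ is irreducible, then $K_h=\QQ[x]/(h)$ is totally real, and we write $d_h$ for its discriminant. In this case $N(h)\neq0$. The roots of $f$ are therefore not real, so $f$ is irreducible over $\QQ$.

\begin{proposition}\label{prop_criterion}
Let $h\in\cP_g$ be irreducible. The Galois group of $f$ is $W_g$ provided that
\begin{enumerate}
\item $K_h$ has no subfields other than $\QQ$ and itself;
\item $f$ is irreducible over every imaginary quadratic field;
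\item $N(h)$ is not a square; and
\item some prime $\ell>g$ not dividing $N(h)$ divides $d_h$ exactly once.
\end{enumerate}
\end{proposition}

\begin{proof}
The prime $\ell$ is tame, so its inertia group acts on the roots of $h$ through a transposition. The Galois group of $h$ is primitive by the first condition, and hence equals $S_g$ by Jordan's theorem.

We have $\prod_i(\alpha_i-\bar\alpha_i)^2=N(h)$. Thus $\chi$ and $\chi\operatorname{sgn}$ are the characters attached to the square roots of $N(h)$ and of $N(h)d_h$. Neither number is a square, so Lemma \ref{lem_group} applies.

Complex conjugation acts as $-1$. In the second case of the lemma, the fixed field of $G_0$ would therefore be an imaginary quadratic field over which $f$ is reducible.
\end{proof}

\section{Counting isogeny classes}
\label{sec_count}

From now on we set
\[ \varepsilon=q^{-g^{2/3}},\qquad\rho=q^{-g^{1/10}},\qquad\Delta=g^{-2},\qquad J=\lceil100\log g\rceil. \]

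\subsection{Flat polynomials}

\begin{definition}
We call $F\in\Omega_g$ \emph{flat} if $|F|\leq\varepsilon$ on some real interval of length $\rho$.
\end{definition}

\begin{lemma}\label{lem_flat}
The flat polynomials have volume at most $q^{-g^{6/5}}v_g$. At most $q^{-g^{6/5}}V_g$ of them lie in $\Lambda$.
\end{lemma}

\begin{proof}
Cut $[0,\pi]$ into $O(1/\rho)$ intervals with lengths between $\rho/8$ and $\rho/4$. A flat $F$ is even and periodic, so it satisfies $|F|\leq\varepsilon$ on one of these intervals. Fix the interval, and let $r=\lfloor g^{11/20}\rfloor$.

Suppose two such polynomials share $c_1,\ldots,c_{g-r}$. Their difference has degree less than $r$ in $x=2\cos\theta$, and is bounded by $2\varepsilon$ on an $x$-interval of length $\gg\rho^2$. By the extremal property of the Chebyshev polynomials, it is bounded on $[-2,2]$ by $2\varepsilon\,O(\rho^{-2})^r\leq\varepsilon^{1/2}$. The coordinates are Fourier coefficients, so they also differ by at most $\varepsilon^{1/2}$.

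Apply Lemma \ref{lem_interval} to the first $g-r$ coordinates, and note that $\varepsilon^{1/2}q^{j/2}\geq1$ for $j>g-r$. We find that the volume, and also the number of lattice points divided by $q^{g(g+1)/4}$, is
\[ \ll\rho^{-1}(5g)^g\varepsilon^{r/2}. \]
Since $\frac{11}{20}+\frac23>\frac65$, the lemma follows from \eqref{eq_volume}.
\end{proof}

\subsection{Local norms}

The zeros $\theta_1,\ldots,\theta_{2g}$ modulo $2\pi$ of any $F\in\cT_g$ are stable under complex conjugation. We have
\begin{equation}\label{eq_product}
|F(\theta)|=\prod_{k=1}^{2g}\Bigl|2\sin\frac{\theta-\theta_k}{2}\Bigr|,\qquad|\sin(u+iv)|^2=\sin^2u+\sinh^2v.
\end{equation}
Let $\cS\supset\Omega_g$ be the set of $F\in\cT_g$ whose zeros all satisfy $|\im\theta|<\Delta$. Define
\[ \Phi F(\theta)=\frac{F(\theta+i\Delta)+F(\theta-i\Delta)}{2\cosh g\Delta}. \]

\begin{lemma}\label{lem_phi}
The map $\Phi$ multiplies each coordinate by a factor in $(0,1]$, and the product of these factors is at least $1/2$. Moreover $\Phi(\cS)\subseteq\Omega_g$. In particular $\vol\cS\leq2v_g$.
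\end{lemma}

\begin{proof}
The factor for $c_j$ is $\cosh((g-j)\Delta)/\cosh(g\Delta)$, and $\cosh(g\Delta)^g\leq e^{1/(2g)}$.

Let $F\in\cS$. The zeros of $F(\theta+i\Delta)$ lie in the lower half-plane, and those of $F(\theta-i\Delta)$ are their conjugates. By \eqref{eq_product} we get $|F(\theta+i\Delta)|>|F(\theta-i\Delta)|$ whenever $\im\theta>0$. So $\Phi F$ has no zeros in the upper half-plane, and by symmetry none in the lower.
\end{proof}

For $F\in\cS$ define a norm on $\cQ$ by
\[ \|Q\|_F=\sup_{\im\theta\geq\Delta}|Q(\theta)/F(\theta)|. \]
The quotient is holomorphic in $w$ on the disc $|w|\leq e^{-\Delta}$, so the supremum is attained on the line $\im\theta=\Delta$.

If $\|X-F\|_F\leq t<1$, then $1-t\leq|X/F|\leq1+t$ on this disc. Hence
\begin{equation}\label{eq_compare}
X\in\cS\quad\text{and}\quad(1-t)\|Q\|_X\leq\|Q\|_F\leq(1+t)\|Q\|_X.
\end{equation}
Let $B(F)=\{X:\|X-F\|_F\leq1/g\}$ and $\beta(F)=\vol B(F)$. As the dimension is $g$, it follows that
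\begin{equation}\label{eq_balls}
X\in B(F)\quad\Longrightarrow\quad\|F-X\|_X\leq\frac1{g-1}\quad\text{and}\quad\beta(X)\asymp\beta(F).
\end{equation}

\begin{lemma}\label{lem_prune}
Let $F\in\Omega_g$ be non-flat. Then $|F|\geq\varepsilon/2$ on the line $\im\theta=\Delta$.

For $1\leq j\leq g$ there is a $Q_j\in\cQ$ with coordinates $c_1=\cdots=c_{j-1}=0$, $c_j=1$ and $|c_{j+i}|\leq(2g)^i$, such that
\[ \|Q_j\|_F\leq25g^8q^{j/6}. \]
\end{lemma}

\begin{proof}
Within distance $\rho$ of any real $\theta$ there is a real $\theta'$ with $|F(\theta')|>\varepsilon$. By \eqref{eq_product} we also have $|F(\theta'+i\Delta)|>\varepsilon$. On the line $\im\theta=\Delta$ we have $|F'/F|\leq g\coth(\Delta/2)\leq3g^3$. The first claim follows since $3g^3\rho\leq\log2$.

Order the roots so that $x_1\leq\cdots\leq x_g$. Let $R$ be the set of the $j$ indices $i$ with $\lfloor ij/g\rfloor>\lfloor(i-1)j/g\rfloor$, and put
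\[ Q_j=\prod_{i\notin R}(2\cos\theta-x_i). \]
Its coordinates are as stated, by \eqref{eq_series} in degree $g-j$.

Fix $\theta$ with $\im\theta=\Delta$ and let $\varphi_i=\log|2\cos\theta-x_i|$. This sequence first decreases and then increases, and it lies between $\log\Delta^2$ and $\log5$. Its total variation is therefore at most $\log(25g^8)$. The partial sums of $\mathbf 1_R(i)-j/g$ lie in $(-1,0]$, and the full sum is zero. Partial summation gives
\[ \Bigl|\sum_{i\in R}\varphi_i-\frac jg\log|F(\theta)|\Bigr|\leq\log(25g^8). \]
Hence $|Q_j(\theta)/F(\theta)|\leq25g^8(2/\varepsilon)^{j/g}\leq25g^8q^{j/6}$.
\end{proof}

Since the $Q_j$ form a triangular system, any lattice $\prod_j\lambda_j\ZZ$ has the fundamental domain
\begin{equation}\label{eq_domain}
\Bigl\{\sum_jt_jQ_j:0\leq t_j<\lambda_j\Bigr\}.
\end{equation}

\subsection{The upper bound}

Put $Y_j=\max(1,\lfloor\varepsilon^3q^{j/2}\rfloor)$. Partition $\Lambda$ into \emph{tiles}, in each of which $a_j$ runs over $Y_j$ consecutive integers for every $j$. Let $\cP_g^+$ be the union of the tiles which contain a non-flat element of $\cP_g$.

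\begin{proposition}\label{prop_upper}
Both $|\cP_g^+|$ and $|\cP_g|$ are at most $e^{O(\log^2g)}V_g$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_flat} it is enough to treat $\cP_g^+$. Let $\Lambda'\supset\Lambda$ be the lattice with spacings $g^{-20}q^{-j/2}$ for $j\leq J$, and $q^{-j/2}$ for $j>J$. For non-flat $F$, Lemma \ref{lem_prune} shows that on its fundamental domain \eqref{eq_domain} the norm $\|\cdot\|_F$ is at most
\[ 25g^8\Bigl(g^{-20}\sum_{j\leq J}2^{-j/3}+\sum_{j>J}2^{-j/3}\Bigr)\leq g^{-10}. \]

Let $G\in\cP_g^+$, and let $F\in\cP_g$ be non-flat and in the same tile. On $\im\theta=\Delta$ we have $|G-F|\leq3g\varepsilon^3$, so $\|G-F\|_F\leq1/2$. By \eqref{eq_compare} we get $G\in\cS$ and $B(G)\subseteq\cS$. For each $X\in B(G)$ we also have $\|\cdot\|_X\leq4\|\cdot\|_F$.

Thus, for such an $X$, the lattice $\Lambda'$ has a fundamental domain on which $\|\cdot\|_X\leq4g^{-10}$. Comparing volumes, the ball of radius $1/(g-1)$ about $X$ in this norm contains $\ll\beta(X)/\covol\Lambda'$ points of $\Lambda'$. By \eqref{eq_balls} we conclude that
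\[ |\cP_g^+|=\int_{\cS}\ \sum_{G\in\cP_g^+}\frac{\mathbf 1_{B(G)}(X)}{\beta(G)}\,dX\ll\frac{\vol\cS}{\covol\Lambda'}\leq2g^{20J}V_g.\qedhere \]
\end{proof}

\subsection{The lower bound}

In the first $J$ coordinates the lattice is too coarse for such a comparison. We therefore begin by showing that enough volume lies close to it.

Let $\Lambda_1=\Phi^{-1}\Lambda$, whose spacings are at most $2q^{-j/2}$, and put $\tau=q^{-\log^4g}$. Let $\cG$ be the set of non-flat $F\in\Omega_g$ whose first $J$ coordinates are within $\tau$ of those of a point of $\Lambda_1$.

\begin{lemma}\label{lem_smallball}
We have $\vol\cG\gtrapprox v_g$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_flat} we may drop the condition that $F$ be non-flat. Call the resulting set $\cG_0$. Let $k=J^2$, and fix a non-flat $F_2\in\Omega_{g-k}$.

Multiplying a power series with constant term $1$ by $1+t_jw^j$ adds $t_j$ to its $j$-th coefficient and fixes the earlier ones. So we can choose real $t_1,\ldots,t_J$ successively, with $|t_j|\leq q^{-j/2}$, such that
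\[ U(w)\,w^{g-k}F_2,\qquad\text{where }U(w)=\prod_{j=1}^J(1+t_jw^j), \]
has the same coefficients of $w,\ldots,w^J$ as the series \eqref{eq_series} of a point of $\Lambda_1$. On the closed unit disc, $|U|\geq\prod_{j\geq1}(1-2^{-j/2})>0$.

As $\deg U<k$, the coefficients of $U$ are the coordinates of a point of $\cT_k$. Let $C$ be the cube of points whose coordinates are within $\tau^2$ of these. For real $\theta$, each $F_1\in C$ equals $2\operatorname{Re}(w^{-k}U_1(w))$ for a polynomial $U_1$ with no zeros in the closed unit disc. By the argument principle $F_1$ has $2k$ real zeros modulo $2\pi$, so $C\subseteq\Omega_k$. Since $J(2g)^J\tau^2\leq\tau$, we have $F_1F_2\in\cG_0$ for all $F_1\in C$.

Write $F_2(\theta)=P(2\cos\theta)$, and let $y_1,\ldots,y_k\in[-2,2]$ be the roots of $F_1$ as a polynomial in $2\cos\theta$. The multiplication map $\Omega_k\times\Omega_{g-k}\to\Omega_g$ has fibres of size at most $g^k$. Its Jacobian is the resultant, of absolute value $\prod_i|P(y_i)|$. We bound the integral of this over $C$ from below.

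Moving each root of the centre of $C$ by at most $\tau^3$ changes the coordinates by at most $k5^k\tau^3\leq\tau^2$. Put $\lambda=\tau^3/(10k)$. Choosing them one at a time, we find intervals $I_1,\ldots,I_k$ of length $\lambda$, at mutual distance at least $\lambda$, such that every choice of $y_i\in I_i$ gives a point of $C$. In particular $I_i\subseteq[-2,2]$.

Each $I_i$ corresponds to a $\theta$-interval of length at least $\lambda/2$. As $F_2$ is not flat, $\max_{I_i}|P|\geq\varepsilon$. Markov's inequality for the derivative then gives $\int_{I_i}|P|\geq\lambda\varepsilon/(8g^2)$. Since $dF_1=\prod_{i<j}|y_i-y_j|\,dy$, we obtain
\[ \int_C\prod_i|P(y_i)|\,dF_1\geq\lambda^{k^2}\Bigl(\frac{\lambda\varepsilon}{8g^2}\Bigr)^k\gtrapprox1. \]
The non-flat $F_2$ have volume at least $v_{g-k}/2\geq4^{-k}v_g/2$. Integrating over them completes the proof.
\end{proof}

\begin{proposition}\label{prop_lower}
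We have $|\cI_g|\gtrapprox V_g$.
\end{proposition}

\begin{proof}
Let $\Lambda_2\subset\Lambda_1$ be the preimage under $\Phi$ of the points with $a_g\equiv1\bmod p$. By Lemma \ref{lem_phi}, $\Phi$ maps $\Lambda_2\cap\cS$ injectively into $\cI_g$.

Let $F\in\cG$. The first $J$ coordinates of $Q_1,\ldots,Q_J$ form a unipotent matrix, whose inverse has entries $e^{O(\log^3g)}$. Adding a combination of these $Q_j$ to $F$, we obtain an $F^*$ whose first $J$ coordinates are exactly those of a point of $\Lambda_1$, with
\[ \|F^*-F\|_F\leq\tau e^{O(\log^3g)}q^{J/6}\leq g^{-10}. \]

Let $\cQ_J\subset\cQ$ be the subspace $c_1=\cdots=c_J=0$. The points of $\Lambda_2$ in $F^*+\cQ_J$ form a coset of a lattice of covolume $\lessapprox q^{-g(g+1)/4}$. Its spacings are at most $2q^{-j/2}$, except that the last is at most $2pq^{-g/2}$. As in \eqref{eq_domain}, it has a fundamental domain on which $\|\cdot\|_F\leq g^{-10}$. Comparing volumes gives
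\[ |\Lambda_2\cap B(F)|\gtrapprox\beta_0(F)\,q^{g(g+1)/4}, \]
where $\beta_0(F)$ is the volume of $\{Q\in\cQ_J:\|Q\|_F\leq1/g\}$.

By the Brunn--Minkowski inequality, the central section of a symmetric convex body is at least as large as any parallel one. So $\beta(F)$ is at most $\beta_0(F)$ times the volume of the projection of $B(F)$ to the first $J$ coordinates.

If $\|Q\|_F\leq1/g$, then Cauchy's estimate bounds the first $J$ Taylor coefficients of $Q/F$ in $w$ by $1$. The first $J$ coordinates of $Q$ are then at most $J(2g)^J$ in absolute value. Hence the projection has volume $e^{O(\log^3g)}$, and $\beta_0(F)\gtrapprox\beta(F)$.

Finally, using \eqref{eq_balls} for the last step,
\[ q^{g(g+1)/4}\vol\cG\lessapprox\int_{\cG}\frac{|\Lambda_2\cap B(F)|}{\beta(F)}\,dF=\sum_{X\in\Lambda_2\cap\cS}\int_{\cG}\frac{\mathbf 1_{B(F)}(X)}{\beta(F)}\,dF\ll|\Lambda_2\cap\cS|. \]
Now apply Lemma \ref{lem_smallball}.
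\end{proof}

\section{Small Galois groups}
\label{sec_small}

\subsection{Irreducibility}

\begin{lemma}\label{lem_reducible}
The reducible $h\in\cP_g$ form a negligible set.
\end{lemma}

\begin{proof}
Their number is at most $\sum_{1\leq d\leq g/2}|\cP_d||\cP_{g-d}|$. Bound the first factor by Lemma \ref{lem_interval}, and the second by Proposition \ref{prop_upper} and \eqref{eq_volume}. The sum is then at most
\[ e^{O(\log^2g)}V_g\sum_{1\leq d\leq g/2}(5g^2)^dq^{-d(g-d)/2}. \]
In the last sum, the term $d=1$ is $\lessapprox1/H$. So is the total of the others, since the $d$-th term is at most $(5g^2q^{-g/4})^d$.
\end{proof}

\subsection{Primitivity}

\begin{lemma}\label{lem_imprimitive}
The irreducible $h\in\cP_g$ for which $K_h$ has a subfield other than $\QQ$ and $K_h$ form a negligible set.
\end{lemma}

\begin{proof}
Let $E\neq\QQ$ be a minimal such subfield, of degree $r$, and put $b=g/r$. Then $r,b\geq2$. The polynomial $h$ is the norm of a monic $u\in\mathcal O_E[x]$ of degree $b$. All conjugates of $u$ have their roots in $[-2\sqrt q,2\sqrt q]$. Let $e_1,\ldots,e_b$ be the coefficients of $u$.

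We first count the fields $E$. Let $e_j$ be the first irrational coefficient. By minimality $E=\QQ(e_j)$. By Lemma \ref{lem_interval} there are at most $b(5b)^bq^{b(b+1)/4}$ choices for $j$ and $e_1,\ldots,e_{j-1}$. These confine all conjugates of $e_j$ to one interval of length $4\gamma$, where $\gamma=bq^{j/2}/j$. As $\log\gamma$ is convex in $j$, we have
\[ \gamma\leq\max(b\sqrt q,\,q^{b/2})\leq q^{3b/4}. \]
Applying Lemma \ref{lem_interval} again leaves at most $(5r)^rq^{3g(r+1)/8}$ choices for the minimal polynomial of $e_j$.

Now fix $E$. A non-zero algebraic integer has a conjugate of absolute value at least $1$. So a cube of side $t$ in $E\otimes\RR=\RR^r$ contains at most $(t+1)^r$ elements of $\mathcal O_E$. Choosing $e_1,\ldots,e_b$ in turn, we get at most $(5b)^gq^{g(b+1)/4}$ choices for $u$.

For given $r$, the total is at most $q^{\kappa g^2+O(g\log g)}$, where
\[ \kappa=\frac1{4r^2}+\frac1{4r}+\frac3{8b}. \]
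One of $r$ and $b$ is at least $\sqrt g$, so $\kappa\leq\frac3{16}+O(g^{-1/2})$. Summing over $r$ gives fewer than $q^{g^2/5}$ polynomials.
\end{proof}

\subsection{Imaginary quadratic subfields}

\begin{lemma}\label{lem_quadratic}
The irreducible $h\in\cP_g$ for which $f$ is reducible over some imaginary quadratic field $E$ form a negligible set.
\end{lemma}

\begin{proof}
Write $f=u\bar u$, with $u\in\mathcal O_E[T]$ monic of degree $g$. Its coefficients $e_j$ have size $q^{O(g)}$, and one of them generates $E$. So there are $q^{O(g)}$ choices for $E$ and $e_g$.

The roots of $u$ have absolute value $\sqrt q$, whence $e_{g-j}=q^{-j}e_g\bar e_j$. Therefore $u$ is determined by $e_g$ and the power sums of its roots with exponents $j\leq g/2$. The $j$-th of these lies in $\mathcal O_E$ and has absolute value at most $gq^{j/2}$, so it takes at most $(2gq^{j/2}+1)^2$ values. The total is at most $q^{g^2/8+O(g\log g)}$.
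\end{proof}

\section{Controlling ramification}
\label{sec_ram}

\subsection{Sparse sets}

\begin{definition}
A subset of $\Lambda$ is \emph{sparse} if it contains a proportion $\lessapprox1/H$ of every tile which meets $\cP_g$.
\end{definition}

By Lemma \ref{lem_flat} and Proposition \ref{prop_upper}, a sparse set meets $\cP_g$ in a negligible set.

Throughout a tile which meets $\cP_g$, the coefficients of $h$ have size $q^{O(g)}$. Fix $a_1,\ldots,a_{g-m}$ and let the remaining coordinates run over the tile. For any integer $D\geq1$, each value of $h$ modulo $D$ occurs with proportion at most
\begin{equation}\label{eq_equi}
\bigl(D^{-1}+Y_{g-m+1}^{-1}\bigr)^m.
\end{equation}
This is at most $3D^{-m}$ when $gD\leq Y_{g-m+1}$.

\begin{lemma}\label{lem_square}
The $h$ for which $|N(h)|$ is a square form a sparse set.
\end{lemma}

\begin{proof}
Write $h\equiv u+vx$ modulo $x^2-4q$, so that $N(h)=u^2-4qv^2$. The proportion of a tile with $v=0$ is at most $1/Y_{g-1}\lessapprox1/H$.

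Otherwise fix $a_1,\ldots,a_{g-1}$. This fixes $v$, and $a_g$ is then determined by $u$. The number of integer solutions of $u^2\pm y^2=4qv^2$ is at most a constant times the number of divisors of $4qv^2$. By the divisor bound this is $\lessapprox1$. As $Y_g\gtrapprox H$, we are done.
\end{proof}

\subsection{Multiple roots}

The \emph{index} $\ind_\ell h$ of a monic polynomial $h$ of degree $g$ at a prime $\ell$ is $g$ minus the number of its distinct roots in $\overline\FF_\ell$. Put $s=\lfloor\sqrt g/2\rfloor$.

\begin{lemma}\label{lem_local}
Let $h_0\in\FF_\ell[x]$ be monic of degree $g$, and let $P$ range over $\FF_\ell[x]$.
\begin{enumerate}
\item At most $(g\ell)^s$ polynomials $P$ of degree less than $2s$ have $\ind_\ell(h_0+P)\geq\sqrt g$.
\item If $\ell>2g$, then among the $P$ of degree less than $2s$, the proportion with $\ind_\ell(h_0+P)\geq2$ is at most $4\ell^{-2}$.
\item Among the $P$ of degree less than $\lceil9g/10\rceil$, the proportion with $\ind_\ell(h_0+P)\geq\sqrt g$ is at most $\ell^{-\sqrt g/5}$.
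\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in\FF_\ell[x]$ be the monic polynomial of largest degree $d$ with $u^2\mid h_0+P$. Then $d$ is at least half the index. If $P$ ranges over the polynomials of degree less than $m$, a given value $d\leq m/2$ occurs with proportion at most $\ell^d\ell^{-2d}=\ell^{-d}$.

Suppose $m=2s$ and $d\geq s$. Then $u$ has a monic factor $u_1\in\overline\FF_\ell[x]$ of degree $s$, and $-P$ is the remainder of $h_0$ on division by $u_1^2$. The coefficients of this remainder are polynomials of degree at most $g$ in those of $u_1$, as one sees by giving the $i$-th coefficient of $u_1$ weight $i$.

Thus $P$ lies in the closure of the image of a map $\mathbb A^s\to\mathbb A^{2s}$ whose components have degree at most $g$. By B\'ezout's theorem this is a variety of dimension at most $s$ and degree at most $g^s$. It therefore has at most $(g\ell)^s$ points over $\FF_\ell$. This proves the first claim.

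If the index is at least $2$, then either $d\geq2$ or there is a triple root in $\FF_\ell$. For $\ell>2g$ the proportion in the second claim is thus at most
\[ \ell^{-2}+\sum_{d\geq2}\ell^{-d}+(g/\ell)^s\leq4\ell^{-2}. \]

For the third claim let $m=\lceil9g/10\rceil$. At most $\ell^{g-d}$ monic polynomials of degree $g$ have a given value of $d$. So a value $d>m/2$ occurs with proportion at most $\ell^{g-m-d}\leq\ell^{-d/2}$. The total is at most $\sum_{d\geq\sqrt g/2}\ell^{-d/2}\leq\ell^{-\sqrt g/5}$.
\end{proof}

\begin{proposition}\label{prop_sieve}
Outside a sparse set, the following hold.
\begin{enumerate}
\item The product of the primes $\ell>2g$ with $\ind_\ell h\geq2$ is less than $H^2$.
\item The product of the primes $\ell$ with $\ind_\ell h\geq\sqrt g$ is at most $Z=q^{g^{3/4}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $z=q^{\sqrt g}$. Call a prime $\ell>2g$ \emph{bad} for $h$ if $\ind_\ell h\geq2$.

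Suppose first that the bad primes up to $z$ have product at least $H$. Then some product $D$ of distinct bad primes lies between $H/Z$ and $Hz/Z$. It has $\omega(D)=O(g/\log g)$ prime factors, and $gD\leq Y_{g-2s+1}$. By \eqref{eq_equi}, Lemma \ref{lem_local} and the Chinese Remainder Theorem, such $h$ make up a proportion at most
\[ 3\sum_D4^{\omega(D)}D^{-2}\lessapprox Z/H\lessapprox1/H \]
of a tile.

Suppose next that the bad primes exceeding $z$ have product at least $H$. Then some product $D\geq H$ of distinct such primes has at most $\sqrt g$ factors. Let $\xi_1,\ldots,\xi_{g-1}$ be the roots of $h'$, and put
\[ R(t)=\operatorname{Res}_x(h+t,h')=\pm g^g\prod_i\bigl(t+h(\xi_i)\bigr),\qquad\delta=\operatorname{disc}_tR. \]
The integer $\delta$ does not depend on $a_g$, and $|\delta|\leq q^{O(g^3)}$. If $\ell$ is bad, then $t^2$ divides $R$ modulo $\ell$. So $\ell$ divides both $\delta$ and $R(0)$.

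As a function of $a=a_{g-1}$ alone, $\delta$ is a polynomial of degree $O(g^2)$. It is not the zero polynomial. Indeed, as $a\to\infty$ the polynomial $a^{-g/(g-1)}h(a^{1/(g-1)}x)$ tends to $x^g+x$, which has $g-1$ distinct critical values. Hence $\delta=0$ on a proportion $O(g^2/Y_{g-1})\lessapprox1/H$ of the tile.

Now fix $a_1,\ldots,a_{g-1}$ with $\delta\neq0$. There are $O(g^3)$ primes exceeding $z$ which divide $\delta$, and so $g^{O(\sqrt g)}$ choices for $D$. For each of them, the condition $D\mid R(0)$ puts $a_g$ in one of at most $g^{\sqrt g}$ classes modulo $D$. As $D\geq Y_g$, each class occurs at most once. The proportion is therefore at most $g^{O(\sqrt g)}/Y_g\lessapprox1/H$.

This proves the first assertion. It also shows that, outside a sparse set, every bad prime is less than $H$. Assume this, and suppose the second assertion fails. There are two cases.

In the first case, some prime $\ell$ with $Z<\ell<H$ has $\ind_\ell h\geq\sqrt g$. We have $Y_{g-2s+1}\geq H^{3/4}\geq\ell^{3/4}$. By \eqref{eq_equi} and Lemma \ref{lem_local}, the proportion of such $h$ is at most
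\[ \sum_{\ell>Z}(g\ell)^s(2\ell^{-3/4})^{2s}\leq\sum_{\ell>Z}\ell^{-s/3}\leq1/H. \]

In the second case, some product $D$ of distinct primes of index at least $\sqrt g$ satisfies $Z<D\leq Z^2$. With $m=\lceil9g/10\rceil$ we have $gD\leq Y_{g-m+1}$. By the last part of Lemma \ref{lem_local}, the proportion is at most $3\sum_{D>Z}D^{-\sqrt g/5}\leq1/H$.
\end{proof}

\subsection{Transpositions}

We use the following bound, which is uniform in the degree.

\begin{theorem}[Couveignes \cite{Cou}]\label{thm_couveignes}
There is an absolute constant $C$ such that, for $n\geq C$ and $X\geq1$, the number of isomorphism classes of number fields of degree $n$ and absolute discriminant at most $X$ is at most $n^{Cn\log^3n}X^{C\log^3n}$.
\end{theorem}

\begin{proposition}\label{prop_transposition}
For every irreducible $h\in\cP_g$ outside a negligible set, some prime $\ell>2g$ not dividing $N(h)$ divides $d_h$ exactly once.
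\end{proposition}

\begin{proof}
We may assume that $h$ satisfies both conclusions of Proposition \ref{prop_sieve}.

Let $e_i$ and $f_i$ be the ramification and residue degrees of the primes of $K_h$ above $\ell$. Then $h$ has at most $\sum f_i$ distinct roots modulo $\ell$, so $\sum(e_i-1)f_i\leq\ind_\ell h$. The exponent of the different at the $i$-th prime is at most $e_i-1+e_i\operatorname{ord}_\ell(e_i)$. Hence
\[ \operatorname{ord}_\ell d_h\leq(1+2\log_2g)\ind_\ell h, \]
and $\operatorname{ord}_\ell d_h\leq\ind_\ell h$ when $\ell>g$.

Suppose there is no prime of the required kind. We bound $\log d_h$ by splitting the primes into three sets.
\begin{itemize}
\item The primes of index at least $\sqrt g$ have product at most $Z$. They contribute $O(g^{7/4}\log g\log q)$.
\item Among the others, those with $\ell\leq2g$ or with index at least $2$ have product $q^{O(g)}$. They contribute $O(g^{3/2}\log g\log q)$.
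\item Every remaining prime factor of $d_h$ exceeds $2g$ and divides $d_h$ exactly once, so it divides $N(h)$. These contribute $O(g\log q)$.
\end{itemize}
By Theorem \ref{thm_couveignes} there are $q^{O(g^{7/4}\log^4g)}$ possibilities for $K_h$. As in the proof of Lemma \ref{lem_imprimitive}, each of these fields contains at most $(4\sqrt q+1)^g$ algebraic integers with all conjugates in $[-2\sqrt q,2\sqrt q]$. This leaves fewer than $q^{g^2/5}$ polynomials $h$.
\end{proof}

\section{Galois groups}
\label{sec_main}

We now drop the assumption that $g$ is large.

\begin{theorem}\label{thm_main}
Let $q$ be a prime power and $g\geq2$. The proportion of classes in $\cI_g$ which are not generic is $q^{-g/2+O(g/\log g)}$. The same is true of the proportion of classes which are not simple.
\end{theorem}

\begin{proof}
For bounded $g$ there is nothing to prove, since $|\cI_g|\leq q^{O(1)}$ and some class is not simple. So let $g$ be large.

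By Lemmas \ref{lem_reducible}, \ref{lem_imprimitive}, \ref{lem_quadratic} and \ref{lem_square} and Proposition \ref{prop_transposition}, the hypotheses of Proposition \ref{prop_criterion} hold outside a negligible subset of $\cP_g$. By Proposition \ref{prop_lower}, the number of non-generic classes is therefore $\lessapprox V_g/H\lessapprox|\cI_g|/H$.

For the other direction, fix an elliptic curve $E$ over $\FF_q$. The map $B\mapsto E\times B$ is an injection $\cI_{g-1}\to\cI_g$. Its image consists of non-simple classes, and these are not generic. By Propositions \ref{prop_upper} and \ref{prop_lower} and \eqref{eq_volume},
\[ |\cI_{g-1}|\gtrapprox V_{g-1}\geq V_g/(4H)\gtrapprox|\cI_g|/H.\qedhere \]
\end{proof}

The \emph{angle rank} of $A$ is the rank of the multiplicative group generated by the numbers $\alpha_i/\bar\alpha_i$.

\begin{theorem}\label{thm_consequences}
Let $q$ be a prime power and $g\geq2$. For all but a proportion at most $q^{-g/2+O(g/\log g)}$ of the classes $[A]\in\cI_g$, the following hold:
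\begin{itemize}
\item $A$ has angle rank $g$;
\item $A$ is absolutely simple, and its geometric endomorphism algebra is the CM field $\QQ(\alpha_1)$ of degree $2g$;
\item $A$ is isogenous over $\FF_q$ to a principally polarised abelian variety.
\end{itemize}
\end{theorem}

\begin{proof}
We may take $g$ large. By Theorem \ref{thm_main}, Lemma \ref{lem_square} and Proposition \ref{prop_lower}, we may assume that $A$ is generic and that $|N(h)|$ is not a square.

Put $\gamma_i=\alpha_i/\bar\alpha_i=\alpha_i^2/q$, and suppose $\prod\gamma_i^{n_i}=1$. Applying the element of $W_g$ which changes only the $i$-th sign gives $\gamma_i^{2n_i}=1$. If $\gamma_i$ were a root of unity, the Galois group of $f_A$ would be soluble. So every $n_i$ is zero, which is the first claim.

It follows that for each $n\geq1$ the $n$-th powers of the roots of $f_A$ are distinct. The Frobenius polynomial of $A$ over $\FF_{q^n}$ is therefore irreducible. The second claim now follows from Tate's theorem \cite{Tate}.

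For the third we use a theorem of Howe \cite{How}: a simple isogeny class over a finite field contains a principally polarised variety if its Frobenius field is a CM field ramified over its real subfield at some finite prime. We have
\[ \operatorname{disc}f_A=q^{g(g-1)}(\operatorname{disc}h)^2N(h). \]
Thus the absolute discriminant of $\QQ(\alpha_1)$ is not a square, and in particular it is not $d_h^2$. Hence $\QQ(\alpha_1)/K_h$ is ramified at a finite prime.
\end{proof}

\begin{thebibliography}{DKRV21}

\bibitem[ABO24]{ABO} T.~C. Anderson, A.~Bertelli and E.~M. O'Dorney, \emph{Galois groups of reciprocal polynomials and the van der Waerden--Bhargava theorem}, preprint, 2024.

\bibitem[AO26]{AO} T.~C. Anderson and E.~M. O'Dorney, \emph{Galois groups of reciprocal polynomials II: Twisted reciprocal polynomials}, arXiv:2603.15875.

\bibitem[BBK26]{BBK} G.~Blachar, E.~Breuillard and G.~Kozma, \emph{Galois groups of random polynomials of large degree}, arXiv:2609.40123.

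\bibitem[Bha25]{Bha} M.~Bhargava, \emph{Galois groups of random integer polynomials and van der Waerden's Conjecture}, Ann. of Math. 201 (2025).

\bibitem[BKK23]{BKK} L.~Bary-Soroker, D.~Koukoulopoulos and G.~Kozma, \emph{Irreducibility of random polynomials: general measures}, Invent. Math. 233 (2023).

\bibitem[BV19]{BV} E.~Breuillard and P.~P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. 223 (2019).

\bibitem[Cha97]{Cha} N.~Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. 87 (1997).

\bibitem[Cou20]{Cou} J.-M. Couveignes, \emph{Enumerating number fields}, Ann. of Math. 192 (2020).

\bibitem[dB50]{dB} N.~G. de Bruijn, \emph{The roots of trigonometric integrals}, Duke Math. J. 17 (1950).

\bibitem[DH98]{DH} S.~A. DiPippo and E.~W. Howe, \emph{Real polynomials with all roots on the unit circle and abelian varieties over finite fields}, J. Number Theory 73 (1998); corrigendum, 83 (2000).

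\bibitem[DKRV21]{DKRV} T.~Dupuy, K.~Kedlaya, D.~Roe and C.~Vincent, \emph{Isogeny classes of abelian varieties over finite fields in the LMFDB}, in Arithmetic Geometry, Number Theory, and Computation, Springer, 2021.

\bibitem[HK25]{HK} D.~Hokken and D.~Koukoulopoulos, \emph{Irreducibility and Galois groups of random reciprocal polynomials of large degree}, preprint, 2025.

\bibitem[How96]{How} E.~W. Howe, \emph{Kernels of polarizations of abelian varieties over finite fields}, J. Algebraic Geom. 5 (1996).

\bibitem[HZ02]{HZ} E.~W. Howe and H.~J. Zhu, \emph{On the existence of absolutely simple abelian varieties of a given dimension over an arbitrary field}, J. Number Theory 92 (2002).

\bibitem[Kow06a]{KowA} E.~Kowalski, \emph{The large sieve, monodromy and zeta functions of curves}, J. Reine Angew. Math. 601 (2006).

\bibitem[Kow06b]{KowB} E.~Kowalski, \emph{Weil numbers generated by other Weil numbers and torsion fields of abelian varieties}, J. London Math. Soc. 74 (2006).

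\bibitem[LT18]{LT} M.~Lipnowski and J.~Tsimerman, \emph{How large is $A_g(\FF_q)$?}, Duke Math. J. 167 (2018).

\bibitem[O'D26]{OD} E.~M. O'Dorney, \emph{Galois groups of twisted reciprocal polynomials: a uniform asymptotic}, arXiv:2609.31613.

\bibitem[Smi24]{Smi} A.~Smith, \emph{Algebraic integers with conjugates in a prescribed distribution}, Ann. of Math. 200 (2024).

\bibitem[Tat71]{Tate} J.~Tate, \emph{Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T.~Honda)}, S\'eminaire Bourbaki, Exp.~352, Lecture Notes in Math. 179, Springer, 1971.

\end{thebibliography}

\end{document}
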